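\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}

\title[Diffeomorphism groups and a theorem of Milnor]{The homology of diffeomorphism groups with finite coefficients and a theorem of Milnor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be the diffeomorphism group of a compact manifold, or the volume-preserving diffeomorphism group of a closed manifold. We show that with finite coefficients the homology of $BG$ is, in every degree, a direct summand of the homology of $G$ made discrete. It follows that every smooth fibre bundle whose rational characteristic numbers vanish is cobordant to a flat bundle.
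\end{abstract}
\maketitle

\section{Introduction}
A basic problem about a diffeomorphism group $G$ is to compare the homology of the underlying discrete group $G^\delta$ with that of the classifying space $BG$, by means of the natural map
\[\iota\colon BG^\delta\to BG.\]
The image of $\iota_*$ consists of the classes that can be represented by flat bundles. With rational coefficients many classes cannot. For example, Morita \cite{Mor} deduced from Bott's vanishing theorem that the Mumford-Miller-Morita classes $e_i$ with $i\geq3$ vanish on all flat surface bundles.

If $G$ is instead a Lie group with finitely many components, then Milnor \cite{Mil} proved that $\iota_*$ is a split surjection with finite coefficients. The corresponding problem for diffeomorphism groups is raised, for instance, in the introduction to \cite{Hur}.
\begin{qu}\label{question}
Is $\iota_*\colon H_*(G^\delta,\F_p)\to H_*(BG,\F_p)$ surjective when $G$ is the diffeomorphism group of a compact manifold?
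\end{qu}
The known results concern particular manifolds or bounded ranges of degrees. For surfaces, Bowden \cite{Bow} proved rational Harer stability for the discrete groups up to degree three. Nariman \cite{Nar1} extended stability to all degrees and answered Question \ref{question} in the stable range. He obtained similar stable results for connected sums of copies of $S^n\times S^n$ in \cite{Nar2}. For a general $n$-manifold, even the connectivity of Haefliger's classifying space predicted by Haefliger and Thurston would only give surjectivity up to degree $n+1$.

We answer Question \ref{question} for all manifolds and in all degrees. Throughout, $M$ is a compact connected smooth manifold of dimension $n\geq1$, and $G$ is one of the following groups with the $C^\infty$-topology:
\begin{itemize}
\item[(a)] the group $\Diff_c(M)$ of diffeomorphisms supported in the interior of $M$;
\item[(b)] the group $\Diff_\omega(M)$ of diffeomorphisms preserving a volume form $\omega$, where $M$ is closed and $n\geq2$.
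\end{itemize}
A space is \emph{$p$-acyclic} if it has the $\F_p$-homology of a point. A map is $p$-acyclic if its homotopy fibres are.

\begin{thm}\label{main}
There are a connected CW complex $P$ and a map $u\colon P\to BG^\delta$ such that $\iota\circ u\colon P\to BG$ is $p$-acyclic for every prime $p$.
\end{thm}

In other words, the universal $M$-bundle becomes flat after a change of base that is invisible to homology with finite coefficients. Passing to covering spaces gives the same statement for any open subgroup of $G$, such as the group of orientation-preserving diffeomorphisms. The next three corollaries hold for these subgroups as well.

\begin{cor}\label{split}
For every local system $A$ of torsion abelian groups on $BG$, the map
\[\iota_*\colon H_*(G^\delta,A)\to H_*(BG,A)\]
is a split surjection. If the integral homology of $BG$ is finitely generated in each degree, then $\iota^*\colon H^*(BG,\Z)\to H^*(G^\delta,\Z)$ is injective.
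\end{cor}

The theorem also has consequences for individual bundles. Suppose that $f\colon B\to BG$ classifies a bundle over a closed oriented manifold. Its \emph{rational characteristic numbers} are the numbers $\langle f^*c\cup p_I(B),[B]\rangle$, where $c\in H^*(BG,\Q)$ has positive degree and $p_I$ is a monomial in the Pontryagin classes.

\begin{cor}\label{bordism}
Every torsion class in $H_*(BG,\Z)$ or in the oriented bordism group $\Omega_*(BG)$ lies in the image of $\iota_*$. In particular, a bundle with structure group $G$ whose rational characteristic numbers vanish is cobordant to a flat bundle with holonomy in $G$.
\end{cor}

Conversely, each rational class that vanishes on flat bundles forces divisible torsion in the homology of the discrete group.

\begin{cor}\label{torsion}
Suppose that $H_k(BG,\Z)$ is finitely generated, and let $r$ be the dimension of the kernel of $\iota^*\colon H^k(BG,\Q)\to H^k(G^\delta,\Q)$. Then $H_{k-1}(G^\delta,\Z)$ has a direct summand isomorphic to $(\Q/\Z)^r$.
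\end{cor}

For a closed oriented surface $\Sigma_g$ with mapping class group $\Gamma_g$, we show that there is an extension of $\Gamma_g$, by a group that is $p$-acyclic for all $p$, which can be realised by area-preserving diffeomorphisms. We also show that in the stable range every surface bundle over an odd-dimensional manifold is cobordant to a flat bundle with area-preserving holonomy (Theorem \ref{surfaces}). For three-dimensional bases and smooth holonomy the latter result is due to Nariman (\cite{Nar1}, Th.\ 0.23).

The proof of Theorem \ref{main} has two steps. We first show that the normal bundle map of Haefliger's classifying space acquires a section once its fibres are completed. We then feed this section into the theorems of Mather-Thurston and McDuff, fibre by fibre over $BG$. The use of flat bundles with abelian holonomy to detect integral classes goes back to Bott and Heitsch \cite{BH}. Nariman \cite{Nar1} used it in codimension two to split the stable homology. In higher codimension, the transfer used by Milnor splits homology but does not provide a section. We replace it by the acyclic complexes of Jackowski, McClure and Oliver \cite{JMO}, which we make discrete. Related discrete models of compact Lie groups appear in \cite{BLO}.

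Milnor further conjectured that for Lie groups $\iota_*$ is an isomorphism with finite coefficients. We do not prove the analogue of this conjecture for diffeomorphism groups, and our method does not decide which rational classes survive on flat bundles.

\section{Results on $B\overline{\Gamma}$}\label{BGamma}
In case (a) we let $\Gamma$ be the groupoid of germs of diffeomorphisms of $\R^n$ and put $K=O(n)$. In case (b) we let $\Gamma$ be the groupoid of germs preserving the standard volume form and put $K=SO(n)$. The normal bundle of the universal Haefliger structure gives a fibration
\[F=B\overline{\Gamma}\to B\Gamma\xrightarrow{\ \nu\ }BK.\]
Elements of $K$ define germs at the origin, so the map $BK^\delta\to BK$ lifts to $B\Gamma$.

Let $\tau_M\colon M\to BK$ classify the tangent bundle, and let $s_0\colon M\to B\Gamma$ be its lift given by the foliation by points. We write $S$ for the component of $s_0$ in the space of lifts of $\tau_M$ that agree with $s_0$ on $\partial M$. The homotopy fibre $B\overline{G}$ of $\iota$ is connected. The horizontal foliation on $B\overline{G}\times M$ has normal bundle $TM$, and hence defines a map $B\overline{G}\to S$. We shall use the following two deep results.

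\begin{lem}[\cite{Thu}, \cite{Mat}, \cite{McD1} in case (a); \cite{McD2}, \cite{McD3} in case (b)]\label{MT}
The map $B\overline{G}\to S$ induces an isomorphism in integral homology.
\end{lem}

\begin{lem}[\cite{Hae}, \cite{Thu}, \cite{McD2}, \cite{McD3}]\label{conn}
In case (a) the space $F$ is $(n+1)$-connected. In case (b) it is $(n-1)$-connected with $\pi_n(F)\cong\R$, and $\pi_{n+1}(F)$ is $\R$ for $n=2$ and zero for $n\geq3$.
\end{lem}

In particular $F$ is simply connected. Let $F_p$ be its Bousfield-Kan $p$-completion, put $\widehat F=\prod_pF_p$, and let $R$ be the homotopy fibre of $F\to\widehat F$. The space $F_p$ is local with respect to $\F_p$-homology. Thus the inclusion of constant maps $F_p\to\operatorname{Map}(T,F_p)$ is a weak equivalence for every $p$-acyclic CW complex $T$.

\begin{lem}\label{completion}
The space $\widehat F$ is $(n+1)$-connected. The space $R$ is simply connected and $(n-1)$-connected, and its homotopy groups are $\Q$-vector spaces.
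\end{lem}
\begin{proof}
There are short exact sequences (\cite{BK}, VI.5.1)
\[0\to\operatorname{Ext}(\Z/p^\infty,\pi_kF)\to\pi_kF_p\to\operatorname{Hom}(\Z/p^\infty,\pi_{k-1}F)\to0.\]
By Lemma \ref{conn} the groups $\pi_kF$ with $k\leq n+1$ are $\Q$-vector spaces, so the outer terms vanish in this range. This proves the first claim. It follows that $\pi_kR\cong\pi_kF$ for $k\leq n$, which gives the connectivity of $R$. Finally, the arithmetic square \cite{DDK} identifies $R$ with the homotopy fibre of the map of rationalisations $F_\Q\to(\widehat F)_\Q$.
\end{proof}

Completion can be carried out fibrewise (\cite{BK}, I.8). We thus have fibrations $\nu_p\colon B\Gamma_p\to BK$ with fibre $F_p$, together with maps $B\Gamma\to B\Gamma_p$ over $BK$. Their fibre product over all primes is a fibration
\[\widehat F\to\widehat{B\Gamma}\xrightarrow{\ \widehat\nu\ }BK.\]
Our first aim is to construct a section of $\widehat\nu$. We shall recognise $p$-acyclic maps by the following standard criterion.

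\begin{lem}\label{criterion}
Let $X$ be connected. If $f\colon Y\to X$ induces an isomorphism on homology with coefficients in $\F_p[\pi_1X]$, then $f$ is $p$-acyclic.
\end{lem}
\begin{proof}
Pulling back to the universal cover of $X$ does not change the homotopy fibre $T$. So we may assume that $X$ is simply connected and that $H_*(X,Y;\F_p)=0$. If $q$ were the least degree with $\widetilde H_q(T,\F_p)\neq0$, then the relative Serre spectral sequence would give $H_{q+1}(X,Y;\F_p)\cong\widetilde H_q(T,\F_p)\neq0$.
\end{proof}

The input from the theory of transformation groups is the existence of acyclic complexes whose isotropy groups are $p$-stubborn. We only need the following part of this result.

\begin{lem}[\cite{JMO}, Th.\ 2.14]\label{JMO}
For every compact Lie group $K$ and every prime $p$ there is a $p$-acyclic $K$-CW complex $X$ such that each isotropy group $H$ has a torus as its identity component and has finite Weyl group $N_K(H)/H$.
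\end{lem}

The finiteness of the Weyl groups allows us to forget the topology of $K$.

\begin{lem}\label{discrete}
For every compact Lie group $K$ and every prime $p$ there is a map $Z\to BK^\delta$ whose composition with $BK^\delta\to BK$ is $p$-acyclic.
\end{lem}
\begin{proof}
Let $X$ be as in Lemma \ref{JMO}, with cells $K/H_\alpha\times D^k$. For closed subgroups $H$ and $L$ of $K$, the fixed set $(K/L)^H$ is a finite union of orbits of $N_K(H)/H$ (\cite{Bre}, II.5.7). It is therefore finite whenever $H$ is an isotropy group of $X$.

We construct a $K^\delta$-CW complex $X'$ with cells $(K/H_\alpha)^\delta\times D^k$ and an equivariant continuous bijection $X'\to X$. We require that $(X')^H\to X^H$ be a homeomorphism for every isotropy group $H$. Suppose that this has been done on $(k-1)$-skeleta. The attaching map of $K/H_\alpha\times D^k$ is determined by a map from $S^{k-1}$ to the $H_\alpha$-fixed set of the $(k-1)$-skeleton. By induction this map is also continuous into the $(k-1)$-skeleton of $X'$, and we use it to attach $(K/H_\alpha)^\delta\times D^k$. On $H$-fixed sets, both constructions attach the cells $(K/H_\alpha)^H\times D^k$ by the same maps. The sets $(K/H_\alpha)^H$ are finite, and so discrete in either topology. This completes the induction.

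Put $Z=EK^\delta\times_{K^\delta}X'$. The composition $Z\to BK^\delta\to BK$ also factors as
\[Z\to EK\times_KX\to BK.\]
We claim that both of these maps induce isomorphisms on homology with coefficients in $\F_p[\pi_0K]$. The second has fibre $X$ and so is $p$-acyclic. For the first, comparison of the skeletal filtrations reduces the claim to the maps $BH_\alpha^\delta\to BH_\alpha$. If the identity component of $H_\alpha$ is a torus of rank $r$, then the homotopy fibre of this map is the classifying space of the discrete group $\R^r$. This space is $p$-acyclic, since $\R^r$ is a $\Q$-vector space. The claim follows, and Lemma \ref{criterion} finishes the proof.
\end{proof}

\begin{lem}\label{section}
The fibration $\widehat\nu\colon\widehat{B\Gamma}\to BK$ has a section.
\end{lem}
\begin{proof}
It suffices to find a section of each $\nu_p$. Take $Z$ as in Lemma \ref{discrete} and replace $q\colon Z\to BK$ by a fibration. Since $q$ factors up to homotopy through $BK^\delta$, it lifts to $B\Gamma$ and hence to $B\Gamma_p$.

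Lifts of $q$ to $B\Gamma_p$ are the same as sections of the fibration over $BK$ whose fibre over $b$ is
\[\operatorname{Map}\big(q^{-1}(b),\nu_p^{-1}(b)\big).\]
As $q^{-1}(b)$ is $p$-acyclic, the inclusion of constant maps is a fibrewise weak equivalence from $\nu_p$ to this fibration. The latter has a section, and hence so does $\nu_p$.
\end{proof}

It remains to see how completion affects the space $S$. Let $\widehat s_0\colon M\to\widehat{B\Gamma}$ be the image of $s_0$. Let $\widehat S$ be the space of lifts of $\tau_M$ to $\widehat{B\Gamma}$ that agree with $\widehat s_0$ on $\partial M$.

\begin{lem}\label{sections}
The space $\widehat S$ is simply connected, and the natural map $S\to\widehat S$ is $p$-acyclic for every prime $p$.
\end{lem}
\begin{proof}
The pair $(M,\partial M)$ is a finite CW pair of dimension $n$, and $\widehat F$ is $(n+1)$-connected. So $\widehat S$ is connected and simply connected by obstruction theory. Since $S$ is connected, the homotopy fibre $T$ of $S\to\widehat S$ is connected too. It is therefore the base component in the space of sections, relative to $\partial M$, of a fibration $Y\to M$ with fibre $R$. Here $Y$ is the homotopy pullback of $B\Gamma\to\widehat{B\Gamma}$ along $\widehat s_0$, and the base point is given by $s_0$.

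We use repeatedly that a connected simple space whose homotopy groups are $\Q$-vector spaces is $p$-acyclic. Put $V=\pi_n(R)$, which is zero in case (a). By Lemma \ref{completion}, the first stage of the fibrewise Postnikov tower is a map $Y\to Y'$ over $M$, where $Y'$ is a bundle of Eilenberg-MacLane spaces $K(V,n)$ with a section. The fibre of $Y\to Y'$ is the $n$-connected cover $R'$ of $R$.

Let $T'$ be the base component in the space of sections of $Y'$ relative to $\partial M$. It is weakly equivalent to a topological abelian group. Its homotopy groups are the twisted cohomology groups $H^{n-k}(M,\partial M;V)$, which are $\Q$-vector spaces. Hence $T'$ is $p$-acyclic.

Next consider the space of sections, relative to $\partial M$, of a fibration over $M$ with fibre $R'$. Attaching the cells of $M$ one at a time exhibits it as the top of a finite tower of fibrations with fibres $\Omega^kR'$, where $0\leq k\leq n$. Each of these is connected and simple, and has $\Q$-vector spaces as its homotopy groups. So this space of sections is $p$-acyclic, and in particular connected. It follows that the fibres of $T\to T'$ are $p$-acyclic. Thus $T$ is $p$-acyclic.
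\end{proof}

\section{Proofs of main results}
We can now assemble these results over the base of the universal bundle.

\begin{proof}[Proof of Theorem \ref{main}]
Let $E\to BG$ be the universal $M$-bundle and let $\tau\colon E\to BK$ classify its vertical tangent bundle. The fibrewise boundary of $E$ is $BG\times\partial M$, and we take $\tau$ to be given by $\tau_M$ there. Let
\[\widehat S\to\mathcal S\to BG\]
be the fibration whose fibre over $b$ consists of the lifts of $\tau|_{E_b}$ to $\widehat{B\Gamma}$ that agree with $\widehat s_0$ on the boundary. To lift a map $f\colon B\to BG$ to $\mathcal S$ is then to lift $\tau$ over $f^*E$, with these boundary values. We have two such lifts.

First, the bundle $\iota^*E$ is flat. Its horizontal foliation is a $\Gamma$-structure whose normal bundle is the vertical tangent bundle, and which is given by $s_0$ near the boundary. This defines a map
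\[\phi\colon BG^\delta\to\mathcal S\]
over $BG$. By construction, the map that $\phi$ induces on homotopy fibres over $BG$ is the composition
\[B\overline{G}\to S\to\widehat S.\]
By Lemmas \ref{MT} and \ref{sections}, this is an $\F_p$-homology isomorphism with simply connected target. So it is $p$-acyclic by Lemma \ref{criterion}. It has the same homotopy fibre as $\phi$, and hence $\phi$ is $p$-acyclic for every $p$.

Second, let $\sigma$ be a section of $\widehat\nu$, as provided by Lemma \ref{section}. Then $\sigma\circ\tau$ is a lift of $\tau$ over all of $E$. Since $\widehat F$ is $(n+1)$-connected, the lifts $\sigma\circ\tau_M$ and $\widehat s_0$ are homotopic over $\partial M$. We use this one homotopy on every fibre of $BG\times\partial M$ and extend it to a homotopy of lifts over $E$. The resulting lift has the required boundary values, and so defines a section
\[\psi\colon BG\to\mathcal S.\]

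Let $P$ be a CW model for the homotopy pullback
\[\xymatrix{P\ar[r]^-{u}\ar[d]_{q}&BG^\delta\ar[d]^{\phi}\\ BG\ar[r]^-{\psi}&\mathcal S.}\]
The map $q$ has the same homotopy fibre as $\phi$. It is therefore $p$-acyclic for every $p$, and $P$ is connected. Composing the square with the projection $\mathcal S\to BG$ gives $q\simeq\iota\circ u$, which proves the theorem.
\end{proof}

In what follows we keep the notation $q=\iota\circ u$. The reduced integral homology groups of the homotopy fibre of $q$ are $\Q$-vector spaces, and so are the groups $H_*(BG,P;\Z)$.

\begin{proof}[Proof of Corollary \ref{split}]
The homotopy fibre of $q$ has trivial reduced homology with coefficients in any torsion abelian group. By the Serre spectral sequence $q_*$ is an isomorphism with coefficients in $A$. Hence $u_*q_*^{-1}$ is a right inverse of $\iota_*$.

Similarly, $q^*$ is an isomorphism with coefficients in $\Z/m$ for every $m$. A class in $H^k(BG,\Z)$ that is killed by $\iota^*$ therefore vanishes modulo $m$, so it is divisible by every $m$. It must be zero if $H^k(BG,\Z)$ is finitely generated.
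\end{proof}

\begin{proof}[Proof of Corollary \ref{bordism}]
Let $h_*$ be integral homology or oriented bordism. By the Atiyah-Hirzebruch spectral sequence, $h_*(BG,P)$ consists of $\Q$-vector spaces. Every torsion class in $h_*(BG)$ maps to zero there. It therefore comes from $h_*(P)$, and hence from $h_*(BG^\delta)$.

Now suppose that $f\colon B\to BG$ has vanishing rational characteristic numbers, and let $f_0\colon B\to BG$ be constant. The numbers $\langle f^*c\cup p_I(B),[B]\rangle$, with $c$ now of arbitrary degree, detect $\Omega_*(BG)\otimes\Q$. They agree for $f$ and $f_0$, so $[B,f]-[B,f_0]$ is a torsion class. Both this class and $[B,f_0]$ lie in the image of $\Omega_*(BG^\delta)$. The same is then true of $[B,f]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torsion}]
Consider the divisible subgroup
\[D=H_k(BG,\Z)\otimes\Q/\Z\subset H_k(BG,\Q/\Z).\]
The image of $H_k(G^\delta,\Q)$ in $H_k(BG,\Q)$ has codimension $r$. If $D'$ denotes the image of this subspace in $D$, then $D/D'\cong(\Q/\Z)^r$.

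Let $s$ be the splitting of Corollary \ref{split} for $A=\Q/\Z$, and let
\[\beta\colon H_k(G^\delta,\Q/\Z)\to H_{k-1}(G^\delta,\Z)\]
be the Bockstein homomorphism. If $x\in D$ and $\beta s(x)=0$, then $s(x)$ lifts to a rational class, and so $x=\iota_*s(x)$ lies in $D'$. Thus $\beta s(D)$ is a divisible torsion group that surjects onto $(\Q/\Z)^r$. Each of its $p$-primary parts is then a direct sum of at least $r$ copies of $\Z/p^\infty$. So $H_{k-1}(G^\delta,\Z)$ contains a copy of $(\Q/\Z)^r$, which is a direct summand because it is divisible.
\end{proof}

Finally we return to surfaces. For $g\geq2$ and an area form $\omega$ on $\Sigma_g$, the theorems of Moser \cite{Mos} and Earle-Eells \cite{EE} give
\[B\Diff_\omega(\Sigma_g)\simeq B\Diff_+(\Sigma_g)\simeq B\Gamma_g.\]

\begin{thm}\label{surfaces}
Let $g\geq2$, and let $G$ be $\Diff_\omega(\Sigma_g)$ or $\Diff_+(\Sigma_g)$.
\begin{enumerate}
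\item There is an extension $1\to N\to\Pi\to\Gamma_g\to1$, with $BN$ $p$-acyclic for all $p$, such that $\Pi\to\Gamma_g$ lifts to a homomorphism $\Pi\to G$.
\item The map $H^*(\Gamma_g,\Z)\to H^*(G^\delta,\Z)$ is injective in all degrees.
\item Let $B$ be a closed oriented $k$-manifold. Suppose either that $g=2$, or that $k$ is odd and $3k\leq2g-2$. Then every oriented $\Sigma_g$-bundle over $B$ is cobordant to a flat bundle with area-preserving holonomy.
\item If $g\geq5$, then $H_{2g-5}(G^\delta,\Z)$ contains $\Q/\Z$ as a direct summand.
\end{enumerate}
\end{thm}
\begin{proof}
By the theorem of Kan and Thurston \cite{KT} there are a discrete group $\Pi$ and a map $B\Pi\to P$ with integrally acyclic homotopy fibre. Composing with $u$ gives a homomorphism $\Pi\to G$ for which $B\Pi\to B\Gamma_g$ is $p$-acyclic for all $p$. The homotopy fibre of this map is connected. Hence $\Pi\to\Gamma_g$ is surjective, and the fibre is the classifying space of its kernel. This proves (1).

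The homology of $\Gamma_g$ is finitely generated in each degree, so (2) follows from Corollary \ref{split}.

For (3) it suffices, by Corollary \ref{bordism}, to check that the rational characteristic numbers vanish. If $g=2$, this holds because $\Gamma_2$ is rationally acyclic \cite{Igu}. If $k$ is odd, then only classes $c\in H^*(\Gamma_g,\Q)$ of odd degree at most $k$ can contribute. When $3k\leq2g-2$ these degrees lie in the stable range \cite{RW}, where the rational cohomology is concentrated in even degrees \cite{MW}.

For (4), the class $e_{g-2}\in H^{2g-4}(\Gamma_g,\Q)$ is non-zero by a theorem of Faber \cite{Fab}. It vanishes in $H^{2g-4}(G^\delta,\Q)$ when $g-2\geq3$, by \cite{Mor}. Now apply Corollary \ref{torsion}.
\end{proof}

Part (1) is false with rational coefficients once $g\geq5$. Indeed, if $N$ were rationally acyclic, then $e_{g-2}$ would survive on $\Pi$ and hence on $G^\delta$. The obstruction that Morita found to lifting the mapping class group thus has no counterpart in cohomology with finite coefficients, whatever the genus or the degree.

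\begin{thebibliography}{McD3}

\bibitem[BH]{BH} R. Bott and J. Heitsch, \emph{A remark on the integral cohomology of $B\Gamma_q$}, Topology \textbf{11} (1972), 141--146.

\bibitem[BK]{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem[Bow]{Bow} J. Bowden, \emph{The homology of surface diffeomorphism groups and a question of Morita}, Proc. Amer. Math. Soc. \textbf{140} (2012), 2543--2549.

\bibitem[Bre]{Bre} G. E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[BLO]{BLO} C. Broto, R. Levi and B. Oliver, \emph{Discrete models for the $p$-local homotopy theory of compact Lie groups and $p$-compact groups}, Geom. Topol. \textbf{11} (2007), 315--427.

\bibitem[DDK]{DDK} E. Dror, W. G. Dwyer and D. M. Kan, \emph{An arithmetic square for virtually nilpotent spaces}, Illinois J. Math. \textbf{21} (1977), 242--254.

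\bibitem[EE]{EE} C. J. Earle and J. Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. \textbf{3} (1969), 19--43.

\bibitem[Fab]{Fab} C. Faber, \emph{A conjectural description of the tautological ring of the moduli space of curves}, in: Moduli of curves and abelian varieties, Aspects Math. E33, Vieweg, 1999, 109--129.

\bibitem[Hae]{Hae} A. Haefliger, \emph{Homotopy and integrability}, in: Manifolds--Amsterdam 1970, Lecture Notes in Math. 197, Springer, 1971, 133--163.

\bibitem[Hur]{Hur} S. Hurder, \emph{Characteristic classes for flat $\Diff(M)$-foliations}, arXiv:2311.09160.

\bibitem[Igu]{Igu} J. Igusa, \emph{Arithmetic variety of moduli for genus two}, Ann. of Math. \textbf{72} (1960), 612--649.

\bibitem[JMO]{JMO} S. Jackowski, J. McClure and B. Oliver, \emph{Homotopy classification of self-maps of $BG$ via $G$-actions. I}, Ann. of Math. \textbf{135} (1992), 183--226.

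\bibitem[KT]{KT} D. M. Kan and W. P. Thurston, \emph{Every connected space has the homology of a $K(\pi,1)$}, Topology \textbf{15} (1976), 253--258.

\bibitem[MW]{MW} I. Madsen and M. Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. \textbf{165} (2007), 843--941.

\bibitem[Mat]{Mat} J. N. Mather, \emph{On the homology of Haefliger's classifying space}, in: Differential topology (Varenna, 1976), Liguori, 1979, 71--116.

\bibitem[McD1]{McD1} D. McDuff, \emph{The homology of some groups of diffeomorphisms}, Comment. Math. Helv. \textbf{55} (1980), 97--129.

\bibitem[McD2]{McD2} D. McDuff, \emph{Local homology of groups of volume preserving diffeomorphisms. I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 609--648.

\bibitem[McD3]{McD3} D. McDuff, \emph{Local homology of groups of volume-preserving diffeomorphisms. II}, Comment. Math. Helv. \textbf{58} (1983), 135--165.

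\bibitem[Mil]{Mil} J. Milnor, \emph{On the homology of Lie groups made discrete}, Comment. Math. Helv. \textbf{58} (1983), 72--85.

\bibitem[Mor]{Mor} S. Morita, \emph{Characteristic classes of surface bundles}, Invent. Math. \textbf{90} (1987), 551--577.

\bibitem[Mos]{Mos} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem[Nar1]{Nar1} S. Nariman, \emph{Stable homology of surface diffeomorphism groups made discrete}, Geom. Topol. \textbf{21} (2017), 3047--3092. Theorem numbers refer to arXiv:1506.00033.

\bibitem[Nar2]{Nar2} S. Nariman, \emph{Homological stability and stable moduli of flat manifold bundles}, Adv. Math. \textbf{320} (2017), 1227--1268.

\bibitem[RW]{RW} O. Randal-Williams, \emph{Resolutions of moduli spaces and homological stability}, J. Eur. Math. Soc. \textbf{18} (2016), 1--81.

\bibitem[Thu]{Thu} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. \textbf{80} (1974), 304--307.

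\end{thebibliography}
\end{document}
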